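\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\mat}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\title[Symmetric Square $L$-functions of Cubic Level]
{Subconvexity for Symmetric Square $L$-functions of Cubic Level}
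\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11F27, 11F70, 11L05}
\keywords{symmetric square $L$-functions, subconvexity, simple supercuspidal
representations, theta series}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic or Maass newform of trivial nebentypus and cubic level
$N^3$, with $N$ squarefree. Its symmetric square $L$-function has conductor
$N^4$, so convexity bounds the central value by $N^{1+\eps}$. We prove the
subconvex bound $N^{27/28+\eps}$. Our main tools are Shimura's integral, taken
against a vector of simple supercuspidal type, and the diagonalization of a
finite sesquilinear form by hyper-Kloosterman sums.
\end{abstract}
\maketitle

\section{Introduction}

Let $H^{\star}_{2k}(q)$ be the set of normalized holomorphic newforms of weight
$2k$, level $q$, and trivial nebentypus. Let $f$ be such a form, or else a Maass
newform of weight $0$, level $q$, and trivial nebentypus, and write
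$\lambda_f(n)$ for its Hecke eigenvalues. Apart from the Euler factors at the
primes dividing $q$, the symmetric square $L$-function $L(s,\sym^2 f)$ is given by
\[
\zeta^{(q)}(2s)\sum_{(n,q)=1}\frac{\lambda_f(n^2)}{n^s},\qquad \mathrm{Re}(s)>1 .
\]
By the work of Shimura \cite{Sh2} and Gelbart--Jacquet \cite{GJ}, it is entire
and satisfies a functional equation. Let $C(f)$ be its conductor. If
$p^\alpha\,\|\,q$, then the exponent of $p$ in $C(f)$ is at most $\alpha+1$, with
equality when $\alpha$ is odd (see \cite[Proposition 2.5]{NPS}). For fixed weight
or Laplace eigenvalue, the convexity bound reads
\begin{equation}\label{convex}
L(1/2,\sym^2 f)\ll C(f)^{1/4+\eps}.
\end{equation}
Can the exponent $1/4$ be lowered? This subconvexity problem arises in quantum
unique ergodicity (see \cite{NPS,Ne1}). It is the basic example of
\emph{conductor dropping}: $C(f)$ is also the conductor of
$L(s,f\times f)=\zeta(s)L(s,\sym^2f)$, in which both factors vary together, and
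the results of Michel and Venkatesh \cite{MV} do not apply.

When $f$ is fixed, subconvex bounds were first obtained by X. Li \cite{Li} in the
$t$-aspect and by Blomer \cite{Bl} for quadratic twists. When $f$ varies,
Soundararajan \cite{So} saves a power of the logarithm for holomorphic forms, and
Khan and Young \cite{KY} save a power in the spectral aspect at points high up on
the critical line. For \emph{squarefree} level $M$, Iwaniec and Michel \cite{IM}
proved that
\begin{equation}\label{IM}
\sum_{f\in H^{\star}_{2k}(M)}|L(1/2,\sym^2f)|^2\ll M^{1+\eps},
\end{equation}
which recovers exactly \eqref{convex}. A subconvex bound for prime level is the
subject of a preprint of Munshi \cite{Mu}. More recently, Mitra \cite{Mi} obtained
the exponent $1/4-1/168$ for a class of forms of level $p^2$ with
\emph{non-quadratic} nebentypus.

For \emph{cubic} level $N^3$, with $N$ squarefree, Pi and Qi \cite{PQ} found an
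exact formula for the first moment of $L(s,\sym^2f)$ weighted by root numbers.
They deduced from its value at $s=1$ that the root numbers are biased towards
$+1$, and K. Martin \cite{Ma} has since determined the bias at every level. The
first moment says nothing about individual values on the critical line, and these
are our concern here.

\subsection*{Main results}

We solve the subconvexity problem for cubic level. The proof allows an arbitrary
cofactor in the level.

\begin{thm}\label{main}
Let $N$ be squarefree and $(M,N)=1$. Let $f$ be a holomorphic or Maass newform of
level $MN^3$ and trivial nebentypus. For $\mathrm{Re}(s)=1/2$ and $\eps>0$, we have
\begin{equation}
L(s,\sym^2 f)\ll |s|^{2}\,M^{1/2+\eps}N^{27/28+\eps},
\end{equation}
where the implied constant depends only on $\eps$ and on the weight or the Laplace
eigenvalue of $f$.
\end{thm}

If $M$ is squarefree, then $C(f)=M^2N^4$, and the bound is subconvex as soon as
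$N$ exceeds any fixed positive power of $M$. We single out the case $M=1$.

\begin{cor}
For every newform $f$ of trivial nebentypus and level $N^3$, with $N$ squarefree,
we have
\[
L(1/2,\sym^2f)\ll C(f)^{\frac14-\frac1{112}+\eps},\qquad
L(1/2,f\times f)\ll C(f)^{\frac14-\frac1{112}+\eps}.
\]
\end{cor}

To our knowledge, these are the first subconvex bounds for self-dual symmetric
squares in a family of non-dihedral forms that are supercuspidal at the growing
primes. By Mellin inversion, smooth sums of the coefficients of $L(s,\sym^2f)$
exhibit cancellation from length $N^{27/14+\eps}$ onwards, whereas the functional
equation requires length $N^{2+\eps}$.

Let us describe the proof when $M=1$ and $N$ is prime. At $N$, the local component
of $f$ is a simple supercuspidal representation (see \cite{GR,KL}). About
$N^2=C(f)^{1/2}$ newforms share this component, so an amplified second moment over
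them would suffice. Shimura's integral \cite{Sh2} expresses the $L$-function as an
inner product $\langle F,\theta h\rangle$, where $F$ comes from $f$, $\theta$ is a
theta series, and $h$ is an Eisenstein series of half-integral weight. The second
moment is then controlled by the integral of $|\theta|^2|h|^2$. We expand
$|\theta|^2$ by Poisson summation, and each frequency gives a sesquilinear form in
the $N+1$ translates of $h$. The zero frequency has eigenvalue $N^2-1$. Our key
observation (Lemma \ref{finite}) is that the eigenvalues at every other frequency
are $0$, $-N-1$, and the hyper-Kloosterman sums $\Kl_4(n;N)\ll N^{3/2}$. We thus
save $N^{1/2}$ \emph{pointwise} on the upper half plane, and this leaves room for
an amplifier. Neither a trace formula nor the quadratic large sieve behind
\eqref{IM} is needed.

Several ideas are borrowed. The amplified Cauchy--Schwarz inequality for periods
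follows \cite{MV}, and the amplifier is a variant of that in \cite{DFI1}. The use
of $\|\theta h\|^2$ to study such moments, and the principle that $|\theta|^2$ has
no cuspidal part, are due to Nelson \cite{Ne1,Ne2,Ne3}. Our vector $F$ is an
analogue of the minimal vectors in \cite{HNS}. Families with a prescribed
supercuspidal component are studied in \cite{PWZ,HPY}.

We conclude with the limits of the method. It saves nothing in $M$, and so it
gives no subconvex bound for level $p^\alpha$ with $\alpha\neq3$. Nor does it give
one in the weight or spectral aspect.

\section{Preliminaries}

A factor $8$ of $N^3$ may be moved into $M$, so from now on $N$ is \emph{odd}.

\subsection{Notation}
Set $q=MN^3$ and $\lambda=\lambda_f$. Implied constants may depend on $\eps$ and
on the weight or eigenvalue of $f$, and $\eps$ may change from line to line. Put
$e(z)=e^{2\pi iz}$ and $e_N(x)=e(x/N)$ for $x\in\Z/N\Z$. Rationals with
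denominator prime to $N$ are reduced modulo $N$ without comment, and $\bar r$ is
the inverse of $r$ modulo $N$. The indices $r$ and $\alpha$ always run over
$(\Z/N\Z)^\times$.

For $z=x+iy\in\HH$ and $\gamma=\mat abcd\in\SL_2(\R)$, put
$d^*z=y^{-2}dx\,dy$ and $j(\gamma,z)=(cz+d)/|cz+d|$. Our basic group is
\[
\Gamma=\big\{\mat abcd\in\SL_2(\Z): 4M\mid c,\ N\mid b\big\},
\]
whose index is $O((MN)^{1+\eps})$. For a row vector $v=(v_1,v_2)\in\R^2$, define
\[
\Phi_z(v)=\exp\Big(-\frac{\pi|v_1z+v_2|^2}{4y}\Big),\qquad
\hgt(z)=\max_{\gamma\in\SL_2(\Z)}\mathrm{Im}(\gamma z).
\]
Then $\Phi_{\gamma z}(v)=\Phi_z(v\gamma)$. On moving $z$ to the standard
fundamental domain and treating $w_1=0$ separately, we find that
\begin{equation}\label{lattice}
\sum_{0\neq w\in\Z^2}\Phi_z(w/X)\ll X^2+X\,\hgt(z)^{1/2}\qquad(X>0).
\end{equation}

For a non-trivial additive character $\psi$ of $\mathbb F_p$ and
$n\in\mathbb F_p^\times$, Deligne's bound \cite[Sommes trig., \S7]{De} states that
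\begin{equation}\label{deligne}
\Kl_4(n;p)=\sum_{x_1x_2x_3x_4=n}\psi(x_1+x_2+x_3+x_4)
\quad\text{satisfies}\quad |\Kl_4(n;p)|\leq4p^{3/2}.
\end{equation}

\subsection{Newforms of cubic level}
If $f$ is holomorphic of weight $2k$, put $\nu=k-1/2$. If $f$ is a Maass form, let
$1/4-\nu^2$ be its eigenvalue and put $k=1$. Let $\kappa\geq k$ be an integer, and
write $(\phi|\gamma)(z)=j(\gamma,z)^{-2\kappa}\phi(\gamma z)$. The raising
operators turn $f$ into a form of weight $2\kappa$ with Fourier expansion
\[
\sum_{n\neq0}\frac{\lambda(|n|)}{\sqrt{|n|}}W(ny)e(nx).
\]
We normalize it so that $W$ is a unit vector in $L^2(\R^\times,d^\times y)$ and
\begin{equation}\label{whittaker}
W(y)=\frac{W_{\kappa,\nu}(4\pi y)}
{|\Gamma(\kappa+\frac12+\nu)\Gamma(\kappa+\frac12-\nu)|^{1/2}}\qquad(y>0),
\end{equation}
where $W_{\kappa,\nu}$ is the Whittaker function (see \cite[\S2]{BH}). In the
Kirillov model, multiplication by $y$ is a fixed linear combination of the weight,
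raising, and lowering operators. Hence $\|yW\|\ll\kappa$, and H\"older's
inequality gives
\begin{equation}\label{Wmoment}
\int_{\R^\times}|W(y)|^2|y|^\eps\,d^\times y\ll\kappa^\eps .
\end{equation}
We shall work with the pieces
\[
F_\alpha(z)=\sum_{\substack{n\neq0\\ n\equiv\alpha\,(\mathrm{mod}\,N)}}
\frac{\lambda(|n|)}{\sqrt{|n|}}\,W\Big(\frac{ny}{N^2}\Big)e\Big(\frac{nx}{N^2}\Big).
\]

\begin{lemma}\label{type}
There is $t\in(\Z/N\Z)^\times$ such that, for all $\gamma=\mat abcd\in\Gamma$,
\[
F_\alpha|\gamma=e_N\big(\alpha a(b/N)+t\bar\alpha cd\big)F_{a^2\alpha}.
\]
\end{lemma}

\begin{proof}
Let $\pi=\otimes\pi_v$ be the automorphic representation generated by $f$, and fix
$p\mid N$. Since $\pi_p$ has conductor $p^3$ and trivial central character, it is
supercuspidal, and its newvector is the characteristic function of $\Z_p^\times$
in the Kirillov model. Thus $f_\alpha(z)=F_\alpha(N^2z)$ is a pure tensor in
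$\pi$. It is new away from $N$, and at $p$ it is the characteristic function
$\xi_\alpha$ of $\alpha+p\Z_p$.

Consider the groups
\[
I^+=\begin{pmatrix}1+p\Z_p&p^{-1}\Z_p\\p^2\Z_p&1+p\Z_p\end{pmatrix},\qquad
I=\begin{pmatrix}1+p\Z_p&\Z_p\\p^3\Z_p&1+p\Z_p\end{pmatrix}.
\]
The map $\mat abcd\mapsto(pb,c/p^2)$ identifies $I^+/I$ with $\mathbb F_p^2$.
Decompose $\pi_p^I$ under $\diag(\Z_p^\times,1)$. The eigenspace of a character
$\chi$ modulo $p$ is the space of vectors of level $p^3$ in
$\pi_p\otimes\chi^{-1}$. This twist again has conductor $p^3$
\cite[Proposition 3.4]{Tu}, so the eigenspace is spanned by its newvector
\cite{Ca}, which is $\chi\cdot 1_{\Z_p^\times}$. Therefore the $\xi_\alpha$ form a
basis of $\pi_p^I$.

The upper unipotent subgroup of $I^+$ acts on the $\xi_\alpha$ by distinct
characters. As $I^+/I$ is abelian, each $\xi_\alpha$ is also an eigenvector of
$\mat10{p^2c}1$, $c\in\Z_p$, with eigenvalue $e(t_\alpha c/p)$, say. Conjugation
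by $\diag(\Z_p^\times,1)$ shows that $t_\alpha=t_1\bar\alpha$. Moreover
$t_1\not\equiv0\,(\mathrm{mod}\,p)$, since otherwise the newvector
$\sum\xi_\alpha$ would have level $p^2$.

Slashing $F_\alpha$ by $\gamma$ amounts to applying to $f_\alpha$, at every finite
place, the inverse of $\gamma'=\mat a{b/N^2}{N^2c}d$. This has no effect away from
$N$. At the primes dividing $N$ we write
\[
\gamma'=\begin{pmatrix}1&0\\N^2c/a&1\end{pmatrix}
\begin{pmatrix}a&0\\0&1/a\end{pmatrix}
\begin{pmatrix}1&b/(aN^2)\\0&1\end{pmatrix}.
\]
By the Chinese remainder theorem, the first factor multiplies $f_\alpha$ by
$e_N(t\bar\alpha c\bar a)$ for a certain unit $t$. The second replaces $\alpha$
with $a^2\alpha$, and the third multiplies by $e_N(\alpha ab/N)$. It remains to
note that $\bar a\equiv d\,(\mathrm{mod}\,N)$.
\end{proof}

\begin{lemma}\label{mass}
We have
\[
\int_{\Gamma\bs\HH}\hgt(z)\sum_\alpha|F_\alpha(z)|^2\,d^*z\ll MN(q\kappa)^\eps .
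\]
\end{lemma}

\begin{proof}
We have $\hgt(z)\ll E(z,1+\eps)$, where $E$ is the Eisenstein series of level one.
The group $\diag(\widehat\Z^\times,1)$ permutes the vectors $F_\alpha\in\pi$
transitively. So the mean of $E\sum_\alpha|F_\alpha|^2$ over $\Gamma\bs\HH$ is
$\varphi(N)$ times the mean of $E|F_1|^2$ over
$\mathrm{PGL}_2(\Q)\bs\mathrm{PGL}_2(\mathbb A)$. By Rankin--Selberg unfolding,
the latter is an absolute constant times the integral in \eqref{Wmoment} times
$\prod_pI_p$, where
\[
I_p=\int_{\GL_2(\Z_p)}\int_{\Q_p^\times}|W_p(\diag(y,1)g)|^2\,|y|_p^\eps\,d^\times y\,dg .
\]
Here $W_p$ is the local Whittaker function of $F_1$, and $\Z_p^\times$ and
$\GL_2(\Z_p)$ have volume one.

The primes $p\nmid q$ contribute at most
$\sum_n\lambda(n)^2n^{-1-\eps}\ll q^\eps$, by Deligne's bound for holomorphic
forms and by \cite[Proposition 19.6]{DFI2} for Maass forms. If $p^m\,\|\,q$ with
$m\geq1$, then every $\GL_2(\Z_p)$-translate of $W_p$ is fixed by the principal
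congruence subgroup of level $p^m$. The inner integrand is therefore supported on
$|y|_p\leq p^m$. As the Kirillov norm is invariant, we get
\[
I_p\leq p^{m\eps}\int_{\Q_p^\times}|W_p(\diag(y,1))|^2\,d^\times y .
\]
The last integral equals $1/(p-1)$ for $p\mid N$. It is at most $4/3$ for
$p\mid M$, because then $\lambda(p)^2\leq1/p$. The lemma follows on multiplying by
the volume of $\Gamma\bs\HH$.
\end{proof}

\subsection{Theta series}
For $\gamma\in\Gamma_0(4)$, let
\[
J(\gamma,z)=\epsilon_d^{-1}\Big(\frac cd\Big)j(\gamma,z)^{1/2}
\]
be the automorphy factor of $y^{1/4}\sum_ne(n^2z)$, with the conventions of
\cite{Sh1}. Thus $\epsilon_d=1$ or $i$ according as
$d\equiv1$ or $3\,(\mathrm{mod}\,4)$. Define
\[
\theta_r(z)=y^{1/4}\sum_{n\equiv r\,(\mathrm{mod}\,N)}e(n^2z/N^2).
\]
We apply \cite[Proposition 2.1]{Sh1} to $\sum_{n\equiv r}e(n^2z/2N)$ and the
matrix $\mat a{2b/N}{Nc/2}d$, and obtain
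\begin{equation}\label{theta}
\theta_r(\gamma z)=J(\gamma,z)\,e_N(r^2ab/N)\,\theta_{ar}(z)\qquad(\gamma\in\Gamma).
\end{equation}

\begin{lemma}\label{poisson}
Let $\ell\geq1$ be prime to $2N$, and put $\Lambda_\ell=2\Z\times\ell^{-1}\Z$. Then
\[
\theta_{r\bar\ell}(\ell^2z)\overline{\theta_r(z)}
=\frac1{2\sqrt\ell}\sum_{v\in\Lambda_\ell}e(v_1v_2/4)\,e_N(-rv_2)\,\Phi_z(v).
\]
Both $\Lambda_\ell$ and the function $e(v_1v_2/4)$ on it are invariant under
$\Gamma_0(4\ell^2)$.
\end{lemma}

\begin{proof}
The left-hand side equals
\[
\sqrt{\ell y}\,\sum_{u\in\Z}\ \sum_{\xi\in \ell\bar\ell r/N+\ell\Z}
e\big(\xi^2z-(\xi-u)^2\bar z\big).
\]
Apply Poisson summation in $\xi$, using
\[
\int_\R e\big(\xi^2z-(\xi-u)^2\bar z+\xi\eta\big)\,d\xi
=\frac{e(u\eta/2)}{2\sqrt y}\,\Phi_z(2u,\eta),
\]
and put $v=(2u,\eta)$ with $\eta\in\ell^{-1}\Z$. This proves the formula. For
$\gamma\in\Gamma_0(4\ell^2)$ it is clear that $v\gamma\in\Lambda_\ell$. The
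product of the coordinates of $v\gamma$ differs from $v_1v_2$ by
$abv_1^2+2bcv_1v_2+cdv_2^2\in4\Z$.
\end{proof}

\subsection{A sesquilinear form and hyper-Kloosterman sums}
Let $\PP=\PP^1(\Z/N\Z)$, on which matrices act from the right, and give $\C^\PP$
the standard inner product. For $\xi\in\C^\PP$ and $g\in\SL_2(\Z/N\Z)$, set
\[
\xi^\wedge(g,r)=\sum_{x\,(\mathrm{mod}\,N)}e_N(-t\bar r^2x)\,\xi_{(x:1)g},
\]
with $t$ as in Lemma \ref{type}. For $v\in(\Z/N\Z)^2$, define
\[
B_v(\xi,\eta)=\frac1{N\varphi(N)}\sum_{g\in\SL_2(\Z/N\Z)}\sum_r
e_N\big(-r\,(vg^{-1})_2\big)\,\xi^\wedge(g,r)\overline{\eta^\wedge(g,r)} .
\]
Let $(v,N)$ be the product of the primes $p\mid N$ with
$v\equiv0\,(\mathrm{mod}\,p)$. Let $\Pi$ be the tensor product, over $p\mid N$, of
the orthogonal projections onto the functions of mean zero on $\PP^1(\mathbb F_p)$.

\begin{lemma}\label{finite}
We have $B_0(\xi,\eta)=c_N\langle\Pi\xi,\eta\rangle$, with
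$c_N=\prod_{p\mid N}(p^2-1)$. For all $v$,
\[
B_v(\xi,\eta)\ll N^{3/2+\eps}(v,N)^{1/2}\,|\xi|\,|\eta| .
\]
\end{lemma}

\begin{proof}
The form $B_v$ is a tensor product over $p\mid N$. We may therefore assume that
$N=p$, with $e_N(-\,\cdot\,)$ replaced by a non-trivial additive character $\psi$,
provided we show that $B_v$ has norm at most $4p^{3/2}$ for $v\neq0$.

Write $\xi^g_x=\xi_{xg}$. A change of variables gives
$B_{vg}(\xi,\eta)=B_v(\xi^g,\eta^g)$. Since $t\neq0$, we have $\xi^\wedge=0$ for
constant $\xi$. Let $\delta$ be the characteristic function of $(0:1)$, so that
$|\Pi\delta|^2=p/(p+1)$. For $g=\mat abcd$, the number $|\delta^\wedge(g,r)|$ is
$1$ if $a\neq0$ and is $0$ otherwise. Note that each $a\neq0$ occurs in $p^2$
matrices $g$.

The form $B_0$ is $\SL_2(\mathbb F_p)$-invariant, and the functions of mean zero
form an irreducible representation. As $B_0(\delta,\delta)=p(p-1)$, the first
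assertion follows.

For $v\neq0$ we may take $v=(0,1)$, so that $(vg^{-1})_2=a$. Now $B_v$ is
invariant under the upper unipotent matrices, and hence their distinct eigenspaces
are orthogonal with respect to $B_v$. The trivial eigenspace is spanned by $1$ and
$\delta$. As $B_v(\delta,\delta)=-p$, the eigenvalues of $B_v$ on it are $0$ and
$-p-1$. The other eigenspaces are the lines spanned by the functions $\xi^{(m)}$,
$m\neq0$, which take the value $\psi(my)$ at $(1:y)$ and vanish at $(0:1)$.

Put $n=tm$, and let $K(u)=\sum_{x\neq0}\psi(x+u/x)$, which is real. If $a\neq0$,
then $(x:1)g=(1:b/a+1/(aX))$ whenever $X=ax+c\neq0$, and therefore
\[
|\xi^{(m)\wedge}(g,r)|^2=K\big(n/(ar)^2\big)^2 .
\]
If $a=0$, then $(x:1)g=(1:-b^2x-bd)$. In this case $|\xi^{(m)\wedge}(g,r)|^2$ is
$p^2$ when $t=m(br)^2$ and is $0$ otherwise. Since $|\xi^{(m)}|^2=p$, the
eigenvalue of $B_v$ on $\xi^{(m)}$ is
\begin{equation}\label{eigenvalue}
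\sum_{r\neq0}\psi(r)K(n/r^2)^2+p\Big(1+\Big(\frac np\Big)\Big).
\end{equation}
The sum over $r$ equals
\[
\sum_{r,x,y\neq0}\psi\Big(r+\frac{x+y}r\Big(1+\frac n{xy}\Big)\Big).
\]
The terms with $x+y=0$ contribute $1-p$. In the others we put $r=(x+y)u$, and the
phase becomes $ux+uy+1/u+n/(uxy)$. Summed over \emph{all} $u,x,y\neq0$, this gives
$\Kl_4(n;p)$, of which the terms with $x+y=0$ account for
$p\big(1+(\frac np)\big)+1-p$. Hence \eqref{eigenvalue} is exactly $\Kl_4(n;p)$,
and we conclude by \eqref{deligne}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $Z\geq1$. Let $V$ be a function supported in $[1,4]$, of total variation at
most $Z$, such that
\begin{equation}\label{V}
|V|\leq4,\qquad\int_0^\infty V(u)u^{-3/4}\frac{du}u=0 .
\end{equation}
For $Y>0$, we consider the sum
\[
S(Y)=\sum_{\substack{n\geq1\\(n,N)=1}}\frac{\lambda(n^2)}n\int_0^\infty
W\Big(\frac{n^2y}{N^2}\Big)e^{-2\pi n^2y/N^2}\,\overline{V(y/Y)}\,y^{-3/4}\frac{dy}y ,
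\]
and we put
\[
U(Y)=Z^{1/2}Y^{-1/2}\log(2+1/Y).
\]
The following estimate will be established in \S\ref{sec4}.

\begin{thm}\label{sum}
Uniformly in $Y$, $Z$, and $\kappa$, we have
\[
S(Y)\ll(q\kappa)^\eps M^{1/2}N^{13/28}\,U(Y).
\]
\end{thm}

For $Y\geq N^2$ we also have the trivial bound $S(Y)\ll e^{-Y/N^2}$, because
$\lambda(n^2)\ll n$ and $\|W\|=1$. The Mellin transform of $S$ is therefore
holomorphic for $\mathrm{Re}(w)>1/2$. Write $w=s/2+1/4$ and
$D(s)=\sum_{(n,N)=1}\lambda(n^2)n^{-s}$. Termwise integration gives
\begin{equation}\label{mellin}
\int_0^\infty S(Y)Y^w\frac{dY}Y
=N^{s-1}D(s)\,\mathscr W(s)\int_0^\infty\overline{V(u)}\,u^{-w}\frac{du}u ,
\end{equation}
where
\[
\mathscr W(s)=\int_0^\infty W(y)e^{-2\pi y}y^{(s-1)/2}\frac{dy}y .
\]
This holds first for $\mathrm{Re}(s)$ large, and then for $\mathrm{Re}(s)>1/2$ by
analytic continuation. By \eqref{whittaker}, \cite[7.621.11]{GRy}, and the
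reflection formula,
\[
\mathscr W(s)=\pm\frac{\cos(\pi s/2)}{\pi(4\pi)^{(s-1)/2}}\cdot
\frac{\Gamma(\frac s2+\nu)\Gamma(\frac s2-\nu)\Gamma(\kappa+\frac{1-s}2)}
{|\Gamma(\kappa+\frac12+\nu)\Gamma(\kappa+\frac12-\nu)|^{1/2}} .
\]

Now fix $0<\eta\leq1/10$, and let $s$ have real part $\sigma=1/2+\eta$. We choose
$\kappa=k+\lceil|s|^2\rceil$. Then
$|\Gamma(\kappa+\frac{1-s}2)|\asymp\Gamma(\kappa+\frac{1-\sigma}2)$, and
Stirling's formula yields
\[
|\mathscr W(s)|\gg|s|^{\sigma-1}\kappa^{-\sigma/2}\gg|s|^{-1}.
\]
Next, let $V_0(u)=u^w$ on $[1,2)$ and $V_0(u)=0$ elsewhere, and choose
\[
\overline{V(u)}=V_0(u)-2^{3/4}V_0(u/2).
\]
This function satisfies \eqref{V}, with $Z\ll|s|$. The last integral in
\eqref{mellin} equals $(1-2^{3/4-w})\log2$, which is bounded away from zero. We
estimate the left-hand side of \eqref{mellin} by Theorem \ref{sum} for
$Y\leq N^3$ and trivially for $Y>N^3$. It follows that
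\[
D(s)\ll_\eta|s|^{3/2+\eta}q^{\eta}M^{1/2}N^{27/28}.
\]

To pass from $D(s)$ to the $L$-function, we use
\[
L(s,\sym^2f)=\zeta^{(q)}(2s)D(s)\prod_{p\mid M}\big(1-\lambda(p)^2p^{-s}\big)
\prod_{p\mid q}L_p(s,\sym^2f).
\]
The inverse roots of the local factors $L_p$ are at most $p^{7/32}$ in absolute
value. This follows from \cite{KS}, since a non-tempered $\pi_p$ is a quadratic
twist of an unramified representation. Hence the two products are $O_\eta(q^\eta)$,
and
\[
L(s,\sym^2f)\ll_\eta|s|^{3/2+\eta}q^{2\eta}M^{1/2}N^{27/28}\qquad(\sigma=1/2+\eta).
\]
By the functional equation and $C(f)\leq q^2$, the same bound holds for
$\sigma=1/2-\eta$ with an extra factor $(q^2|s|^3)^\eta$. Theorem \ref{main}
follows from the Phragm\'en--Lindel\"of principle on taking $\eta$ small.

\section{Proof of Theorem \ref{sum}}\label{sec4}

Throughout this section, $\ell$ is a positive integer prime to $2q$, and
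$\delta_\ell=\diag(\ell,1/\ell)$. Let $\mathscr B_\ell$ be the set of matrices
\[
\beta=\frac1\ell\begin{pmatrix}a&b\\0&d\end{pmatrix},\qquad
ad=\ell^2,\quad d>0,\quad b\ (\mathrm{mod}\,d),\quad(a,b,d)=1,
\]
where the representatives $b$ are taken divisible by $N^2$. If $\Gamma'$ is any of
$\SL_2(\Z)$, $\Gamma_0(4M)$, and $\Gamma$, then
$\Gamma'\delta_\ell\Gamma'=\Gamma'\delta_\ell^{-1}\Gamma'$ is the disjoint union
of the cosets $\Gamma'\beta$.

\subsection{The integral representation}
Let $\widetilde\Gamma$ be defined in the same way as $\Gamma$, but over the ring
of rationals with denominator prime to $2q$. For $\gamma\in\widetilde\Gamma$ and a
vector $X=(X_r)$, put
\[
(\rho(\gamma)X)_r=e_N\big(r^2a(b/N)+t\bar r^2cd\big)X_{ar}.
\]
One checks directly that $\rho$ is a unitary representation. Hence
$G\|\gamma=\rho(\gamma)^{-1}(G|\gamma)$ defines a right action on vector-valued
functions $G=(G_r)$ on $\HH$. Let $\mathscr L$ be the Hilbert space of
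$\Gamma$-invariant $G$ that are square-integrable on $\Gamma\bs\HH$. Each $\alpha$
has $O(N^\eps)$ square roots, so Lemmas \ref{type} and \ref{mass} show that
\begin{equation}\label{F}
F=(F_{r^2})_r\in\mathscr L,\qquad
\|F\|^2\ll\|\hgt^{1/2}F\|^2\ll MN(q\kappa)^\eps .
\end{equation}

Put $\upsilon(\gamma,z)=j(\gamma,z)^{2\kappa}J(\gamma,z)^{-1}$. Let $\mathscr H$
be the space of bounded measurable functions $H\colon\HH\to\C^\PP$, supported where
$\hgt$ is bounded, such that
\begin{equation}\label{H}
H_x(\gamma z)=\upsilon(\gamma,z)H_{x\gamma}(z)\qquad(x\in\PP,\ \gamma\in\Gamma_0(4M)).
\end{equation}
Its inner product is given by integration over $\Gamma_0(4M)\bs\HH$. For
$H\in\mathscr H$, define
\[
\Theta(H)_r(z)=\theta_r(z)\,H(z)^\wedge(1,r).
\]
If $\gamma\in\Gamma$, then $(x:1)\gamma=(a^2x+ac:1)$, and so
$\xi^\wedge(\gamma,r)=e_N(t\bar r^2cd)\,\xi^\wedge(1,ar)$. Together with
\eqref{theta}, this shows that $\Theta(H)\in\mathscr L$.

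Let $\Gamma_\infty=\pm\mat1\Z01$. We shall apply $\Theta$ to the incomplete
Eisenstein series $E^Y\in\mathscr H$ given by
\[
E^Y_x(z)=\sum_{\substack{\gamma\in\Gamma_\infty\bs\Gamma_0(4M)\\(0:1)\gamma=x}}
\upsilon(\gamma,z)^{-1}\,V\big(\mathrm{Im}(\gamma z)/Y\big).
\]
The cosets $\Gamma_\infty\gamma$ with $(d,N)=1$ are exactly those that meet
$\Gamma$. For $\gamma\in\Gamma$, by \eqref{theta}, the $r$-th component of
$(\theta_rV(y/Y))_r\|\gamma$ is
\[
\theta_r(z)\,e_N(-t\bar r^2c\bar d)\,\upsilon(\gamma,z)^{-1}\,V\big(\mathrm{Im}(\gamma z)/Y\big).
\]
Thus $\Theta(E^Y)$ is the sum of these vectors over
$(\Gamma\cap\Gamma_\infty)\bs\Gamma$, and unfolding gives
\begin{equation}\label{unfold}
\langle F,\Theta(E^Y)\rangle=\int_0^\infty\!\!\int_0^N\sum_rF_{r^2}(z)\,
\overline{\theta_r(z)V(y/Y)}\,d^*z=2N\,S(Y).
\end{equation}

\subsection{The norm of the Eisenstein series}
For $H\in\mathscr H$, let $H^0(y)$ denote the constant term
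$\int_0^1H_{(0:1)}(x+iy)\,dx$. Unfolding gives
\begin{equation}\label{constant}
\langle H,E^Y\rangle=\int_0^\infty H^0(y)\overline{V(y/Y)}\,\frac{dy}{y^2}.
\end{equation}

\begin{lemma}\label{norm}
We have $\|E^Y\|\ll U(Y)$.
\end{lemma}

\begin{proof}
By \eqref{constant}, it suffices to prove that $(E^Y)^0(y)\ll Z\log^2(2+1/Y)$ for
$Y\leq y\leq4Y$. We have
\[
(E^Y)^0(y)=V(y/Y)+\sum_{\substack{c>0\\4MN\mid c}}g(c)\int_\R
\Big(\frac z{|z|}\Big)^{\frac12-2\kappa}V\Big(\frac y{Yc^2|z|^2}\Big)dx,
\]
where $g(c)=\sum_{d\,(\mathrm{mod}\,c)}\epsilon_d^{-1}(\frac cd)$. Now
$\epsilon_d^{-1}=\frac{1-i}2+\frac{1+i}2\chi_{-4}(d)$, and $(\frac c\cdot)$ is an
even character modulo $c$ that is principal only when $c$ is a square. So
$g(c)=\frac{1-i}2\varphi(c)$ if $c=m^2$, and $g(c)=0$ if $c$ is not a square. The
condition $4MN\mid m^2$ has the form $m_0\mid m$.

Put $R=(y/(Y|z|^2))^{1/4}$. Apart from a constant, the sum over $c$ under the
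integral is
\[
\sum_{m_0\mid m}\varphi(m^2)V(R^4/m^4)
=\sum_{d\leq R}\frac{\mu(d)}d\sum_{[d,m_0]\mid m}m^2V(R^4/m^4).
\]
The function $u^2V(R^4/u^4)$ on $u>0$ has total variation $O(ZR^2)$, and its
integral vanishes by \eqref{V}. Each inner sum is therefore $O(ZR^2)$. The whole
expression vanishes unless $R\geq1$, and $R^2\leq2/|z|\leq 2/Y$. Hence
\[
(E^Y)^0(y)\ll1+Z\log(2+1/Y)\int_{|z|\leq2}\frac{dx}{|z|}\ll Z\log^2(2+1/Y).\qedhere
\]
\end{proof}

\subsection{Hecke operators and the main estimate}
On $\mathscr L$ we define
\[
R_\ell G=\frac1\ell\sum_{\beta\in\mathscr B_\ell}G\|\beta,\qquad
T(\ell^2)=\sum_{d\mid\ell}\frac d\ell\,R_d .
\]
By strong approximation, the Hecke algebra of $(\widetilde\Gamma,\Gamma)$ is the
restricted tensor product of the spherical Hecke algebras of $\SL_2(\Q_p)$ for
$p\nmid2q$. The operators $T(\ell^2)$ are thus self-adjoint and satisfy the usual
relations
\begin{equation}\label{hecke}
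T(m^2)T(n^2)=\sum_{d\mid(m^2,n^2)}T(m^2n^2/d^2).
\end{equation}
The $r$-th component of $T(\ell^2)F$ is
$\ell^{-1}\sum_{ad=\ell^2}\sum_{b\,(\mathrm{mod}\,d)}F_{r^2d\bar a}((az+N^2b)/d)$.
The Fourier expansion and the Hecke relations for $\lambda$ then give
\begin{equation}\label{eigen}
T(\ell^2)F=\lambda(\ell^2)F .
\end{equation}

For $H\in\mathscr H$, put $(D_\ell H)_x(z)=H_{x\delta_\ell^{-1}}(\ell^2z)$. The
formula for $J$ shows that
$\upsilon(\delta_\ell\gamma\delta_\ell^{-1},\ell^2z)=\upsilon(\gamma,z)$ for
$\gamma\in\Gamma_0(4M\ell^2)$. Hence $D_\ell H$ satisfies \eqref{H} for such
$\gamma$, and we may define
\[
Q_\ell(H,H')=\frac1\ell\int_{\Gamma_0(4M\ell^2)\bs\HH}
\langle D_\ell H(z),H'(z)\rangle\,d^*z .
\]
The projection $\Pi$ preserves $\mathscr H$ and commutes with $D_\ell$.

To obtain bounds that are uniform in $M$, we descend to level one. Define
$u_H\geq0$ by
\[
u_H(z)^2=\sum_{g\in\Gamma_0(4M)\bs\SL_2(\Z)}|H(gz)|^2 .
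\]
As $g$ runs over $\Gamma_0(4M\ell^2)\bs\Gamma_0(\ell^2)$, both $g$ and
$\delta_\ell g\delta_\ell^{-1}$ run over $\Gamma_0(4M)\bs\SL_2(\Z)$. So for every
$\Gamma_0(\ell^2)$-invariant function $\Omega\geq0$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{descent}
\int_{\Gamma_0(4M\ell^2)\bs\HH}\Omega(z)|H(\ell^2z)||H(z)|\,d^*z
\leq\int_{\Gamma_0(\ell^2)\bs\HH}\Omega(z)u_H(\ell^2z)u_H(z)\,d^*z .
\end{equation}

The next proposition is the heart of the proof. It holds for an arbitrary
$H\in\mathscr H$.

\begin{prop}\label{key}
We have
\begin{align*}
\langle R_\ell\Theta(H),\Theta(H)\rangle={}&\frac{c_N}{2\sqrt\ell}\,Q_\ell(\Pi H,H)\\
&+O\Big(N^{3/2+\eps}\ell^{1/2+\eps}\int_{\Gamma_0(4M)\bs\HH}
\big(\ell+\hgt(z)^{1/2}\big)|H(z)|^2\,d^*z\Big).
\end{align*}
\end{prop}

\begin{proof}
The $r$-th component of $\Theta(H)\|\delta_\ell$ is
$\theta_{r\bar\ell}(\ell^2z)\,(D_\ell H(z))^\wedge(1,r)$. After unfolding the
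double coset, the left-hand side becomes
\[
\frac1\ell\int_{(\Gamma\cap\Gamma_0(\ell^2))\bs\HH}\sum_r
\theta_{r\bar\ell}(\ell^2z)\overline{\theta_r(z)}\;
(D_\ell H(z))^\wedge(1,r)\,\overline{H(z)^\wedge(1,r)}\,d^*z .
\]
The group $\Gamma_0(4M\ell^2)$ maps onto $\SL_2(\Z/N\Z)$, and
$\Gamma\cap\Gamma_0(\ell^2)$ is the preimage of a subgroup of order $N\varphi(N)$.
We insert Lemma \ref{poisson}, and replace $z$ by $gz$ with
$g\in\Gamma_0(4M\ell^2)$. By \eqref{H}, this changes both arguments $(1,r)$ into
$(g,r)$, the factors $\upsilon$ cancelling. By the invariance in Lemma
\ref{poisson}, it also changes $e_N(-rv_2)$ into $e_N(-r(vg^{-1})_2)$. Summing
over the cosets, we arrive at the identity
\[
\langle R_\ell\Theta(H),\Theta(H)\rangle=\frac1{2\ell^{3/2}}
\int\limits_{\Gamma_0(4M\ell^2)\bs\HH}\sum_{v\in\Lambda_\ell}
e\Big(\frac{v_1v_2}4\Big)\Phi_z(v)\,B_v\big(D_\ell H(z),H(z)\big)\,d^*z .
\]

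By Lemma \ref{finite}, the term $v=0$ is the stated main term. For the other
terms, put $\Lambda=\Z\times\ell^{-1}\Z\supset\Lambda_\ell$ and
\[
\Omega(z)=\sum_{0\neq v\in\Lambda}(v,N)^{1/2}\,\Phi_z(v).
\]
This function is invariant under $\Gamma_0(\ell^2)$. It is also invariant under
$z\mapsto-1/(\ell^2z)$, which interchanges $u_H(z)$ and $u_H(\ell^2z)$. By Lemma
\ref{finite}, \eqref{descent}, and the inequality $2uu'\leq u^2+u'^2$, the terms
$v\neq0$ contribute
\begin{equation}\label{error}
\ll\frac{N^{3/2+\eps}}{\ell^{3/2}}\int_{\SL_2(\Z)\bs\HH}u_H(z)^2
\sum_{g\in\Gamma_0(\ell^2)\bs\SL_2(\Z)}\Omega(gz)\,d^*z .
\end{equation}

The cosets $g$ are parametrized by their bottom rows in $\PP^1(\Z/\ell^2\Z)$. For
$w\in\Z^2$, we have $w/\ell\in\Lambda g$ if and only if $w$ is a multiple of the
bottom row modulo $\ell$. If $(w_1,w_2,\ell)=m$, this determines the image of the
bottom row in $\PP^1(\Z/(\ell/m)\Z)$, which leaves $O(\ell^{1+\eps}m)$ cosets.
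Consequently, by \eqref{lattice},
\begin{align*}
\sum_g\Omega(gz)&\ll\ell^{1+\eps}\sum_{m\mid\ell}\sum_{d\mid N}m\,d^{1/2}
\sum_{0\neq w\in\Z^2}\Phi_z(dmw/\ell)\\
&\ll(\ell N)^\eps\,\ell^2\big(\ell+\hgt(z)^{1/2}\big).
\end{align*}
Inserting this into \eqref{error} completes the proof.
\end{proof}

\subsection{The zero frequency}
The error term in Proposition \ref{key} grows in the cusps, so we truncate. For
$y_0\geq1$, write
\[
E^Y=E^\flat+E^\sharp,
\]
where $E^\flat$ is supported on $\hgt\leq y_0$ and $E^\sharp$ on $\hgt>y_0$. Both
lie in $\mathscr H$ and have norm $O(U(Y))$.

\begin{lemma}\label{zero}
If $\ell^2\leq y_0$, then $Q_\ell(\Pi E^\flat,E^\flat)\ll\ell^\eps U(Y)^2$.
\end{lemma}

\begin{proof}
We start from
\begin{equation}\label{three}
Q_\ell(\Pi E^\flat,E^\flat)=Q_\ell(\Pi E^\flat,E^Y)-Q_\ell(E^Y,\Pi E^\sharp)
+Q_\ell(\Pi E^\sharp,E^\sharp).
\end{equation}
For the first two terms, we claim that every $H\in\mathscr H$ satisfies
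\begin{equation}\label{tempered}
|Q_\ell(H,E^Y)|+|Q_\ell(E^Y,H)|\ll\ell^\eps U(Y)\|H\| .
\end{equation}
Indeed, $Q_\ell(H,E^Y)=\langle H',E^Y\rangle$, where $H'\in\mathscr H$ is given by
\[
H'_x(z)=\frac1\ell\sum_{\gamma\in\Gamma_0(4M\ell^2)\bs\Gamma_0(4M)}
\upsilon(\gamma,z)^{-1}(D_\ell H)_{x\gamma^{-1}}(\gamma z).
\]
Write $\delta_\ell\gamma=\gamma'\beta$ with $\gamma'\in\Gamma_0(4M)$ and
$\beta\in\mathscr B_\ell$. The summand is then $H_{x\beta^{-1}}(\beta z)$ times
$\upsilon(\gamma',\beta z)/\upsilon(\gamma,z)$. Since $\upsilon^4=j^{8\kappa-2}$
and $j(\gamma',\beta z)=j(\gamma,z)$, this quotient is a fourth root of unity, and
by continuity it is independent of $z$. As $\beta$ fixes $(0:1)$, we obtain
\[
(H')^0(y)=\frac1\ell\sum_{ad=\ell^2}c(a,d)\,H^0(ay/d),\qquad|c(a,d)|\leq d .
\]
By \eqref{constant} and Lemma \ref{norm},
\[
|Q_\ell(H,E^Y)|\leq\frac1\ell\sum_{ad=\ell^2}a\,|\langle H,E^{aY/d}\rangle|
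\ll\frac{\|H\|}\ell\sum_{ad=\ell^2}a\,U(aY/d)\ll\ell^\eps U(Y)\|H\| .
\]
After the substitution $z\mapsto z/\ell^2$, the same argument with
$\delta_\ell^{-1}$ in place of $\delta_\ell$ applies to $Q_\ell(E^Y,H)$. This
proves \eqref{tempered}.

For the last term of \eqref{three}, put $u=u_{E^\sharp}$. By \eqref{descent},
\[
|Q_\ell(\Pi E^\sharp,E^\sharp)|\leq\frac1\ell\sum_{ad=\ell^2}\
\sum_{b\,(\mathrm{mod}\,d)}\int_{y_0}^\infty\!\!\int_0^1
u(z)\,u\Big(\frac{az+b}d\Big)d^*z .
\]
Since $ay_0/d\geq1$, we have
\[
\sum_{b\,(\mathrm{mod}\,d)}\int_{y_0}^\infty\!\!\int_0^1u\Big(\frac{az+b}d\Big)^2d^*z
=a\int_{ay_0/d}^\infty\int_0^1u(z)^2\,d^*z\leq a\|E^\sharp\|^2 .
\]
By the Cauchy--Schwarz inequality, each pair $(a,d)$ contributes at most
$\ell^{-1}\sqrt{ad}\,\|E^\sharp\|^2\ll U(Y)^2$.
\end{proof}

\subsection{Amplification}
Let $A$ be a large absolute constant, and set
\[
L=AN^{1/14}\log^2(3q),\qquad y_0=(2L)^8,\qquad U=U(Y),\qquad G=\Theta(E^\flat).
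\]

We first dispose of $E^\sharp$. Proposition \ref{key}, with $\ell=1$ and
$H=\hgt^{-1/2}E^\sharp$, gives
\[
\|\hgt^{-1/2}\Theta(E^\sharp)\|^2\ll N^{2+\eps}y_0^{-1/2}U^2 .
\]
By \eqref{F} and the Cauchy--Schwarz inequality,
\begin{equation}\label{high}
\langle F,\Theta(E^\sharp)\rangle\ll(q\kappa)^\eps M^{1/2}N^{3/2}L^{-2}U .
\end{equation}

We turn to $G$. For $\ell\leq(2L)^4$, Proposition \ref{key} and Lemma \ref{zero}
give
\begin{equation}\label{matrix}
\langle R_\ell G,G\rangle\ll q^\eps N^2U^2\big(\ell^{-1/2}+L^6N^{-1/2}\big).
\end{equation}
By the definition of $T(\ell^2)$, the same bound holds for
$\langle T(\ell^2)G,G\rangle$.

There are $\gg L/\log L$ primes $p\in[L,2L]$ that do not divide $2q$. For each of
them $\lambda(p^2)^2=1+\lambda(p^2)+\lambda(p^4)$, so one of $|\lambda(p^2)|$ and
$|\lambda(p^4)|$ is at least $1/3$. Hence there are $h\in\{1,2\}$ and a set
$\mathscr P$ of $\gg L/\log L$ such primes with $|\lambda(p^{2h})|\geq1/3$. Define
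\[
\mathscr T=\sum_{p\in\mathscr P}\mathrm{sgn}\big(\lambda(p^{2h})\big)\,T(p^{2h}).
\]
By \eqref{hecke},
\[
\mathscr T^2=\sum_{p\in\mathscr P}\sum_{i=0}^{2h}T(p^{2i})
+\sum_{\substack{p,p'\in\mathscr P\\p\neq p'}}\pm\,T\big((pp')^{2h}\big).
\]
Every operator here is $T(\ell^2)$ with $\ell\leq(2L)^4$, and $\ell\geq L^2$ in
the second sum. It follows from \eqref{matrix} that
\[
\|\mathscr TG\|^2\ll q^\eps N^2U^2\big(L+L^8N^{-1/2}\big)\ll q^\eps N^2U^2L .
\]
On the other hand, \eqref{eigen} shows that $F$ is an eigenvector of the
self-adjoint operator $\mathscr T$, with eigenvalue $\gg L/\log L$. Therefore
\begin{equation}\label{low}
\langle F,G\rangle\ll\frac{\log L}L\,\|F\|\,\|\mathscr TG\|
\ll(q\kappa)^\eps M^{1/2}N^{3/2}L^{-1/2}U .
\end{equation}
Combining \eqref{unfold}, \eqref{high}, and \eqref{low}, we obtain
\[
S(Y)\ll(q\kappa)^\eps M^{1/2}N^{1/2-1/28}\,U(Y).
\]
This proves Theorem \ref{sum}, and with it Theorem \ref{main}.

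\end{document}
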